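\documentclass[leqno,11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\on}{\operatorname}

\newtheorem{itheorem}{Theorem}
\newtheorem{iquestion}[itheorem]{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{iremark}[itheorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Contact Domains And Robust Non-Convexity At Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that every compact domain in standard contact space of dimension at least five can be moved, by a $C^0$-small isotopy, into a $C^2$-open set of domains none of whose interiors is convex at infinity. Thus Giroux's genericity theorem fails in higher dimensions even after the boundary is discarded. In this open set, the interiors of any given contactomorphism type form a meagre subset. The same holds in the boundary of any Liouville domain with vanishing first Chern class. The proof uses a concave version of the heterodimensional plug of Chaidez-Huang, whose bifurcations are detected from the interior by filtered symplectic homology.
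\end{abstract}

\maketitle

\section{Introduction} \label{sec:introduction}

An open contact manifold is \emph{convex at infinity} if it has an exhausting function whose derivative along some contact vector field is positive outside of a compact set. This finiteness condition goes back to Eliashberg-Gromov \cite{eg}. It holds for the interior of a compact contact manifold with convex boundary, for a manifold with cylindrical ends, and for a manifold that has an exhausting contact Morse function with finitely many critical points. Fauteux-Chapleau and Helfer \cite{fh} defined contact homology for open manifolds under a hypothesis of this kind.

The most basic open contact manifolds are the interiors of \emph{domains}, by which we mean compact codimension zero sub-manifolds with non-empty smooth boundary. Such an interior has finite type as a smooth manifold. One would like to know if it typically has finite type as a contact manifold.

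\begin{iquestion}[Genericity At Infinity] \label{qu:main} Are the domains whose interiors are convex at infinity dense among all domains in the $C^k$-topology?
\end{iquestion}

\noindent This is the counterpart for open manifolds of the density problem for convex hypersurfaces, although we have not seen it printed in this form. The answer is yes for $k = \infty$ in dimension three by Giroux \cite{g}, and yes for $k = 0$ in all dimensions by Honda-Huang \cite{hh}. In both cases the boundary itself is made convex. That route was recently closed by Chaidez \cite{c} and Chaidez-Huang \cite{ch}.

\begin{itheorem} \cite{ch} \label{thm:ch} In dimension at least five, every closed orientable hypersurface can be moved by a $C^0$-small isotopy into a $C^2$-open set of non-convex hypersurfaces.
\end{itheorem}

\noindent Theorem \ref{thm:ch} leaves Question \ref{qu:main} open. Its obstruction is a heteroclinic orbit on the boundary, and a contactomorphism between interiors need not extend to the boundary. For example, the interior of every smooth ball in standard $\R^3$ is standard by Eliashberg \cite{e93}, whether or not the boundary is convex.

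In this paper, we show that the mechanism behind Theorem \ref{thm:ch} can be made visible from the interior. Throughout, $(Y,\xi)$ denotes a closed connected contact manifold of dimension $2n+1 \ge 5$ that bounds a Liouville domain with $c_1 = 0$. Examples are Brieskorn manifolds, cosphere bundles of closed orientable manifolds, and the standard sphere, which contains standard $\R^{2n+1}$.

\begin{itheorem}[Main Result] \label{thm:main} Every domain in $Y$ can be moved by an arbitrarily $C^0$-small isotopy into a $C^2$-open set $\mathcal{U}$ of domains, none of which has an interior that is convex at infinity.
\end{itheorem}

\noindent Question \ref{qu:main} therefore has a negative answer for $2 \le k \le \infty$, in every dimension above three and in every isotopy class of domains in $Y$. We do not treat $k = 1$.

\subsection{Moduli Of Interiors} There is a companion question about stability. Near a domain with convex boundary the contactomorphism type of the interior does not change, so in dimension three it is locally constant on an open and dense set of domains. On $\mathcal{U}$ the opposite is true. Write
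\[
D \prec D' \qquad\text{if}\qquad D \subset \on{int}(D')
\]
and call a set of domains an \emph{antichain} if no two of its elements are related by $\prec$.

\begin{itheorem}[Robust Moduli] \label{thm:moduli} For any contact manifold $\Omega$, the set of $D \in \mathcal{U}$ whose interior is contactomorphic to $\Omega$ is a countable union of antichains. In particular, it is meagre in the $C^\infty$-topology and it has countable intersection with every strictly nested family.
\end{itheorem}

\noindent The closest earlier results concern specially chosen examples. Eliashberg \cite{e91} and Tripp \cite{t} found uncountable families of contact structures on open $3$-manifolds with an end of positive genus. Fauteux-Chapleau and Helfer \cite{fh} and Uljarevi\'c \cite{u} found exotic tight contact structures on Euclidean spaces by puncturing Brieskorn spheres. We also understand that Ajij, Eliashberg, Mj, Pancholi and Polterovich have announced work on continuous invariants of open contact manifolds, but we have no written account to compare with. The new feature of Theorems \ref{thm:main} and \ref{thm:moduli} is that they hold on open sets of domains of arbitrary topology.

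\subsection{Rigidity Of Collars} Both theorems follow from a non-squeezing property for arbitrarily thin collars, in the spirit of Eliashberg-Kim-Polterovich \cite{ekp}.

\begin{itheorem}[Collar Rigidity] \label{thm:collar} Every domain in $Y$ can be moved by an arbitrarily $C^0$-small isotopy into a $C^2$-open set $\mathcal{U}$ such that the following holds for all $D_0 \prec D_1 \prec D_2$ in $\mathcal{U}$.
\begin{itemize}
\item[(a)] If $D_2 \prec D_3 \in \mathcal{U}$, then no compactly supported contact isotopy of $\on{int}(D_3)$ fixes $D_0$ pointwise and moves $D_2$ into $D_1$.
\item[(b)] No contactomorphism $\on{int}(D_2) \to \on{int}(D_1)$ restricts to the identity on $D_0$.
\end{itemize}
\end{itheorem}

\begin{iremark}[Locality] Theorem \ref{thm:collar} only concerns a neighborhood of the boundary, and the deduction of Theorems \ref{thm:main} and \ref{thm:moduli} from it does not use the filling. All three results therefore hold for a domain in an arbitrary contact manifold, provided that its cooriented boundary has the same contact germ as that of a domain in some $Y$. One example is the complement of a Darboux ball in any closed contact manifold of dimension at least five, tight or not.
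\end{iremark}

\subsection{Neutral Orbits And Concave Plugs} We next describe the proof. The return map of a closed characteristic rescales the contact form, and the orbit is \emph{positive}, \emph{negative} or \emph{neutral} according to whether the factor is greater than, less than or equal to one. The key idea of \cite{ch} is to create a small closed characteristic and then alter its return map, so as to produce a robust heterodimensional cycle between positive and negative orbits. We take this idea as our starting point.

An orbit that divides its time suitably between the two halves of such a cycle is neutral. When the boundary moves outward through a neutral orbit, a closed Reeb orbit enters the interior and contributes a generator to symplectic homology. In general these generators could cancel each other, or be lost among infinitely many others of the same degree. The plug of \cite{ch} gives no control over either problem, so we build a new one with three properties.
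\begin{itemize}
\item Neutral orbits occur along every outward motion of the boundary, however short.
\item All neutral orbits are births of a positive-negative pair, so all generators have even degree.
\item The plug is twisted, so that only finitely many neutral orbits have any given degree.
\end{itemize}
The first property comes from the covering property of a Bonatti-D\'iaz blender \cite{bd}. The second comes from the concavity of a generating function. We do not use Theorem \ref{thm:ch} itself.

\begin{iremark}[Related Methods] Concave center maps were used to study heterodimensional skew products by D\'iaz-Gelfert-Rams \cite{dgr}, and our generating function is a contact form of the anti-integrable limit of Aubry-Abramovici \cite{aa}. Probing an open set by contact Hamiltonians supported in it is the idea behind the invariants of \cite{ekp,u}. Gong-Hu \cite{gh} have used heterodimensional cycles to obtain fast growth of short Floer bars for contactomorphisms.
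\end{iremark}

We close with a question. It asks whether, in the presence of a filling, the interior generically remembers if the boundary was convex.

\begin{iquestion} Does a $C^2$-generic domain in $Y$ either have convex boundary or have an interior that is not convex at infinity?
\end{iquestion}

\subsection*{Outline} Section \ref{sec:background} fixes conventions and reduces Theorems \ref{thm:main} and \ref{thm:moduli} to Theorem \ref{thm:collar}. The plug is built in Section \ref{sec:plug} and inserted in Section \ref{sec:insertion}. Section \ref{sec:homology} contains the input from Floer theory, and Section \ref{sec:rigidity} proves Theorem \ref{thm:collar}.

\section{Contact Hamiltonians And Convexity At Infinity} \label{sec:background}

In this section, we set up notation and carry out the soft part of the argument.

\subsection{Contact Hamiltonians} Let $\alpha$ be a contact form with Reeb vector field $R$. The contact vector field of a function $h$ is given by $\alpha(X_h) = h$ and $\iota_{X_h}d\alpha = dh(R)\alpha - dh$. Where $h > 0$, it is the Reeb vector field of $\alpha/h$. If $\varphi$ is a coorientation preserving contact embedding and $h$ is compactly supported in its source, then $\varphi_*h$ denotes the Hamiltonian of $\varphi_*X_h$, extended by zero. Closed orbits are always allowed to be multiply covered.

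Let $m = n-1 \ge 1$ and let $P = \R^{2m+1}$, with points $p = (z,x,y)$ and contact form $\alpha_P = dz - y \cdot dx$. Write $S^1 = \R/\Z$. A function $H$ on $S^1_t \times P$ determines a hypersurface
\[
\{s = -H\} \qquad\text{in}\qquad \big(S^1_t \times \R_s \times P, \; \alpha_P + s\,dt\big)
\]
Its characteristics are the solutions of
\begin{equation} \label{eq:characteristics}
\dot{x} = -H_y \qquad \dot{y} = H_x + yH_z \qquad \dot{z} = H - y \cdot H_y
\end{equation}
The time one map $F$ satisfies $(F^k)^*\alpha_P = e^{\ell_k}\alpha_P$, where $\ell_k$ is the integral of $H_z$ along the solution over $[0,k]$. Note that both $F$ and $\ell_1$ change by a $C^1$-small amount when $H$ changes by a $C^2$-small amount.

\begin{definition}[Neutral Orbit] A \emph{neutral orbit} of $H$ with \emph{winding} $k \ge 1$ is a solution whose initial point $p$ satisfies $F^k(p) = p$ and $\ell_k(p) = 0$, considered up to integer time shifts.
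\end{definition}

\noindent If $H$ depends on a parameter $\tau$, then $\alpha_P(\partial_\tau p(t))$ has time derivative $H_z \cdot \alpha_P(\partial_\tau p(t)) + \partial_\tau H$. Therefore
\begin{equation} \label{eq:monotone}
\partial_\tau H > 0 \qquad\text{implies}\qquad \alpha_P(\partial_\tau F^k) > 0
\end{equation}

\subsection{Reduction To Collar Rigidity} Let $\mathcal{U}$ be as in Theorem \ref{thm:collar}.

\begin{proof} (Theorem \ref{thm:main}) Suppose that the interior of $D_3 \in \mathcal{U}$ is convex at infinity, with exhausting function $\phi$ and contact vector field $V$. Choose $D_0 \prec D_3$ in $\mathcal{U}$, and then $a$ such that $\phi < a$ on $D_0$ and $d\phi(V) > 0$ on $\{\phi \ge a\}$. Choose $D_1 \prec D_2 \prec D_3$ in $\mathcal{U}$ with $\{\phi \le a+2\} \subset D_1$, and $a'$ such that $\phi < a'$ on $D_2$. Multiply the Hamiltonian of $-V$ by a function that is $1$ on $\{a+1 \le \phi \le a'\}$ and has compact support in $\{\phi > a\}$. The resulting flow fixes $D_0$ and eventually moves $D_2$ into $\{\phi \le a+2\}$. This contradicts Theorem \ref{thm:collar}(a).
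\end{proof}

The next argument is borrowed from the theory of exotic smooth structures on $\R^4$ (cf. \cite{df}).

\begin{proof} (Theorem \ref{thm:moduli}) Fix $D_0 \prec D_0'$ in $\mathcal{U}$. Call two contact embeddings $D_0' \to \Omega$ equivalent if they agree on $D_0$ after one of them is composed with a contactomorphism of $\Omega$. Equivalence classes are open in the $C^\infty$-topology. Indeed, two nearby embeddings differ near $D_0$ by a compactly supported diffeomorphism of $\Omega$ close to the identity, and Gray stability corrects this to a contactomorphism without changing it near the image of $D_0$. The space of embeddings is separable and metrizable, so there are countably many classes.

For each $D \in \mathcal{U}$ with interior contactomorphic to $\Omega$, choose a contactomorphism $\on{int}(D) \to \Omega$ and choose $D_0 \prec D_0' \prec D$ from a fixed countable dense subset of $\mathcal{U}$. Label $D$ by $(D_0,D_0')$ and the class of the induced embedding of $D_0'$. There are countably many labels. Two domains with the same label have interiors that are contactomorphic by a map equal to the identity on $D_0$. By Theorem \ref{thm:collar}(b), the domains with a given label form an antichain. Finally, an antichain is nowhere dense, because $\prec$ is an open condition and every non-empty open set contains a nested pair.
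\end{proof}

\section{A Concave Heterodimensional Plug} \label{sec:plug}

In this section, we construct the dynamics of the plug. When a Hamiltonian is only defined on a subset of $S^1 \times P$, we only consider orbits contained in that subset.

\begin{proposition}[Concave Plug] \label{prop:plug} There is a bounded smooth function $b:\R \to \R$ with $b' > 0$, and a compactly supported smooth function $K$ on $S^1 \times P$, with the following property. Let
\[
Q(x,y) = -\sum_{i=1}^m x_i \, b(y_i) \qquad\text{and}\qquad H_* = z + Q + K
\]
For every sufficiently large compact box $\Pi \subset P$, there is a $C^2$-neighborhood $\mathcal{H}$ of $H_*$ in $C^\infty(S^1 \times \Pi)$ such that the following holds.
\begin{itemize}
\item[(a)] (Births) Let $p$ be the initial point of a neutral orbit of $H \in \mathcal{H}$ with winding $k$, and let $A = T_pF^k$. Then
\[
(-1)^m\det(A|_{\ker\alpha_P} - \on{Id}) > 0 \qquad\text{and}\qquad d\ell_k(\zeta) < 0
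\]
where $\zeta$ is the unique vector with $A\zeta = \zeta$ and $\alpha_P(\zeta) = 1$.
\item[(b)] (Abundance) If $H_\tau$ for $\tau \in [0,1]$ is a smooth path in $\mathcal{H}$ with $\partial_\tau H_\tau > 0$, then some $H_\tau$ has a neutral orbit.
\end{itemize}
\end{proposition}

\noindent The vector $\zeta$ exists by the first inequality, since $A - \on{Id}$ takes values in $\ker\alpha_P$.

\subsection{Construction} We build $H_*$ in three steps.

\vspace{3pt}

\noindent {\bf Step 1: Center Maps.} Let $\lambda_\pm:\R \to (-\infty,4]$ be smooth, concave and non-decreasing, with $\lambda_\pm(z) = (3z \mp 1)/2$ for $z \le 2$. Set
\[
g_0(z) = -10^{-3}e^{-(z+2)} \qquad\text{and}\qquad g_\pm = \lambda_\pm + g_0
\]
For each letter $j \in \{0,+,-\}$ we have $g_j' > 0$, $g_j'' < 0$ and $g_j \le 4$. Moreover, $g_j(z) \le z-1$ for $z \le -20$. Let $q_0 = 0$ and $q_\pm = (\pm 20,0,\dots,0)$ in $\R^m$. Let $B_j$ be the closed ball of radius $5$ about $q_j$, let $B$ be the union of the three balls, and let $J = [-20,20]$. For a large constant $L$, let $g(z,x)$ be a regularized maximum of the four functions
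\[
g_j(z) - 2|x-q_j|^2 \qquad\text{and}\qquad g_\infty(z,x) = ez - |x|^2 - L
\]
Here a regularized maximum is a smooth function, non-decreasing in each entry, that commutes with adding a constant to all entries, lies between $\max$ and $\max + \frac{1}{2}$, and equals the largest entry when that exceeds the others by $1$. Then $g_z > 0$ everywhere and $g = g_\infty$ outside of a compact set. We fix $L$ so large that $z_\infty = L/(e-1)$ exceeds $21$ and
\begin{equation} \label{eq:wells}
g = g_j(z) - 2|x-q_j|^2 \text{ near } J \times B_j \qquad\quad g \le -45 \text{ on } J \times (\R^m \setminus \on{int}(B))
\end{equation}

\noindent {\bf Step 2: The Return Map.} For $\mu > 0$, the formula
\begin{equation} \label{eq:map}
y' = g_z y + g_x \qquad x' = x - \mu y' \qquad z' = g(z,x) - \tfrac{\mu}{2}|y'|^2
\end{equation}
defines a contactomorphism of $P$ that multiplies $\alpha_P$ by $g_z$. Let $F_\infty$ be the same map with $g_\infty$ in place of $g$. Then (\ref{eq:map}) is the composition of $F_\infty$ with the contact lift of the diffeomorphism $(z,x) \mapsto (z + (g-g_\infty)/e,\,x)$. The straight line isotopy to this diffeomorphism lifts to a contact isotopy whose Hamiltonian is independent of $y$ and compactly supported in $(z,x)$. Fix
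\[
R_1 > 1 + \max_{J \times B}\; (2 + |g_x|)/g_z
\]
Cutting off the Hamiltonian at large $|y|$ gives a compactly supported contact isotopy $\psi_t$ such that $F_\infty \circ \psi_1$ agrees with (\ref{eq:map}) on $\{|y| \le R_1\}$. We take $\psi_t$ to be constant for $t$ near $0$ and $1$. Fix $R_0 \ge 25$ such that $\psi_1$ is supported in $\{|x| \le R_0\}$. None of these choices involve $\mu$. We now fix $\mu$ large compared to all of them.

\vspace{3pt}

\noindent {\bf Step 3: The Hamiltonian.} The map $F_\infty$ fixes $(z_\infty,0,0)$ and acts on each pair $(x_i,y_i)$ by a matrix with determinant $e$ and trace $1 + e + 2\mu$. The eigenvalues are thus $e^\nu$ and $e^{1-\nu}$ for some $\nu > 1$. By lifting a linear symplectic change of basis and translating $z$, we obtain new coordinates in which $\alpha_P$ is unchanged and $F_\infty$ is the time one map of $z - \nu\, x \cdot y$.

In the new coordinates, choose a slab $\mathcal{S} = \{\max_i |y_i| \le R_2\}$ whose interior contains the support of $\psi_1$ and the compact set that was $J \times B \times \{|y| \le R_1\}$ in the old coordinates. Choose $b$ bounded with $b' > 0$ and $b(y) = \nu y$ for $|y| \le R_2$. Let $\Phi_t$ be the flow of $z + Q$. The isotopy $\Phi_t \circ \psi_t$ is generated by $H_* = z + Q + K$ for a compactly supported $K$. Its time one map $F_*$ satisfies
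\begin{equation} \label{eq:slab}
F_* = F_\infty \circ \psi_1 \text{ on } \mathcal{S} \qquad F_*(\mathcal{S}) \subset \on{int}(\mathcal{S}) \qquad \ell_1 = 1 \text{ outside of } \mathcal{S}
\end{equation}
The conclusions of Proposition \ref{prop:plug} do not depend on the coordinates, so we use the old coordinates for the rest of this section. We take $\Pi$ so large that its interior contains the time one trajectories of $H_*$ starting in $J \times B \times \{|y| \le R_1\}$. From now on, a subscript $i$ indexes the points of an orbit.

\subsection{Localization And Generating Functions} We first show that neutral orbits only see the three center maps.

\begin{lemma}[Localization] \label{lem:localization} If $\mathcal{H}$ is small, then every point $p_i = (z_i,x_i,y_i)$ at which a neutral orbit of $H \in \mathcal{H}$ meets $\{t = 0\}$ satisfies $z_i \in J$, $x_i \in B$ and $|y_i| < 3R_0/\mu$.
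\end{lemma}

\begin{proof} By (\ref{eq:slab}), a periodic orbit of $F$ either lies in $\mathcal{S}$ or misses it, and in the second case it is not neutral.

Next consider a bounded bi-infinite orbit of $F_\infty \circ \psi_1$. Let $X$ be the maximum of $R_0$ and $\sup|x_i|$. Since $\psi_1$ preserves $\{|x| \le X\}$, the equation $x' = x - \mu y'$ for $F_\infty$ gives $|y_i| \le 2X/\mu$ for all $i$. If $|x_i| > R_0$, then $y_{i+1} = ey_i - 2x_i$ and so $|x_i| \le X/2$. Hence $X = R_0$ and $|y_i| \le 2R_0/\mu$. As $H \to H_*$, any limit of periodic orbits in $\mathcal{S} \cap \Pi$ is a bounded orbit of this kind. Thus the neutral orbits of $H \in \mathcal{H}$ satisfy $|y_i| < 3R_0/\mu \le 1$ when $\mathcal{H}$ is small.

At such points $F$ is close to (\ref{eq:map}), and so
\[
z_{i+1} \le g(z_i,x_i) + \tfrac{1}{4} \le \Gamma(z_i) \qquad\text{where}\qquad \Gamma(z) = \max\{g_0(z),g_+(z),g_-(z),ez-L\} + \tfrac{3}{4}
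\]
The function $\Gamma$ is increasing, and $\Gamma(z) < z$ on $(-\infty,-20] \cup [20,z_\infty-1]$. Therefore a periodic orbit has either $|z_i| < 20$ for all $i$, or $z_i > z_\infty - 1$ for all $i$. In the second case $g(z_i,x_i) > 19$, so $g = g_\infty$ near $(z_i,x_i)$ and $\ell_1(p_i)$ is close to $1$. Such an orbit is not neutral. In the first case $g(z_i,x_i) > -21$, so $x_i \in B$ by (\ref{eq:wells}).
\end{proof}

For the map (\ref{eq:map}), the functions $(z,x,x')$ are coordinates on $J \times B \times \{|y| \le R_1\}$, and for fixed $(z,x)$ the values of $x'$ cover a neighborhood of $B$. Both facts persist for $H \in \mathcal{H}$. We can thus write $z' = S(z,x,x')$ on $J \times B \times B$. The contact condition says that
\begin{equation} \label{eq:generating}
S_z = e^{\ell_1} \qquad S_x = -S_z\, y \qquad S_{x'} = y'
\end{equation}
The right hand sides are $C^1$-close to those for $H_*$. Hence, on $J \times B_j \times B$, the function $S$ is $C^2$-close to
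\[
g_j(z) - 2|x-q_j|^2 - \tfrac{1}{2\mu}|x-x'|^2
\]
Since $\mu$ is large, we may shrink $\mathcal{H}$ to obtain the following on each convex set $J \times B_j \times B_{j'}$.
\begin{itemize}
\item[(S1)] The Hessian of $S$ is negative definite and $S_z > 0$.
\item[(S2)] The difference between $S$ and $g_j(z) - 2|x-q_j|^2$ is at most $1/100$.
\item[(S3)] If $j = \pm$ and $z \le 2$ then $S_z \ge 1$. If $j = 0$ and $z \ge -2$ then $S_z \le 1/2$.
\end{itemize}

\subsection{Births} We now compute the two signs in Proposition \ref{prop:plug}(a).

\begin{proof} (Proposition \ref{prop:plug}(a)) Use the coordinates $V_1 = \delta x$ and $V_2 = \delta x + \mu\,\delta y$ on $\ker\alpha_P$. At the points in Lemma \ref{lem:localization}, the differential of (\ref{eq:map}) is
\[
V_1' = 4\mu V_1 + \big[V_1 - g_j'(V_2 - V_1) - \mu g_j''(y \cdot V_1)y\big] \qquad\quad V_2' = V_1
\]
The bracket is at most $C_0(|V_1| + |V_2|)$ with $C_0$ independent of $\mu$, so we may assume that $4\mu > 3C_0 + 4$. For $H \in \mathcal{H}$, each step of the orbit thus has the form $(V_1,V_2) \mapsto (4\mu V_1 + E_1,E_2)$, where $E_1$ and $E_2$ are linear and
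\[
|E_1| \le (C_0+1)(|V_1| + |V_2|) \qquad\quad |E_2| \le \tfrac{5}{4}|V_1| + \tfrac{1}{4}|V_2|
\]
Multiply $E_1$ and $E_2$ at every step by $\sigma \in [0,1]$. A periodic solution of the resulting recursion has $\max|V_2| \le 2\max|V_1|$, and then $4\mu\max|V_1| \le (3C_0+4)\max|V_1|$, so it vanishes. Hence $\det(A|_{\ker\alpha_P} - \on{Id})$ is non-zero and has the same sign as the determinant at $\sigma = 0$, which is $(-1)^m((4\mu)^k - 1)^m$.

For the second sign, let $r_i = e^{-\ell_i}$ with $r_0 = 1$, and let $\delta$ denote the derivative with respect to the initial point along $\zeta$. Evaluating $S$ at $(z_i,x_i,x_{i+1})$, the equations (\ref{eq:generating}) read
\[
r_i = r_{i+1}S_z \qquad r_iy_i = -r_{i+1}S_x \qquad r_{i+1}y_{i+1} = r_{i+1}S_{x'}
\]
Set $\Theta_i = \delta r_i\,\delta z_i - \delta(r_iy_i) \cdot \delta x_i$. Differentiating these equations and $z_{i+1} = S$, the terms with $\delta r_{i+1}$ cancel and we find
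\[
\Theta_{i+1} - \Theta_i = -r_{i+1}\on{Hess}S\,(\delta z_i,\delta x_i,\delta x_{i+1}) > 0
\]
by (S1). On the other hand, $r_k = 1$ and $A\zeta = \zeta$ give $\Theta_k - \Theta_0 = \delta r_k \cdot \alpha_P(\zeta) = -d\ell_k(\zeta)$.
\end{proof}

\subsection{Abundance} This is where the heterodimensional cycle enters. Near $z = 0$, the letter $0$ contracts the contact form and the letters $\pm$ expand it. The orbits that we find spend a long time in each regime.

\begin{proof} (Proposition \ref{prop:plug}(b)) Let $S^\tau$ be the generating function of $H_\tau$. By (\ref{eq:monotone}) and (\ref{eq:generating}), we have $\partial_\tau S^\tau = \alpha_P(\partial_\tau F) \ge 2\epsilon$ for some $\epsilon > 0$. A \emph{$\tau$-chain} with itinerary $(j_i)$ is a sequence
\[
(z_i,x_i) \in J \times B_{j_i} \qquad\text{with}\qquad z_{i+1} \le S^\tau(z_i,x_i,x_{i+1})
\]

\noindent {\bf Step 1: Thresholds Are Neutral.} Suppose that some $k$-periodic itinerary has a $k$-periodic $1$-chain but no $k$-periodic $0$-chain. By compactness there is a least $\tau > 0$ for which it has a $k$-periodic $\tau$-chain. By (S2), we have $S^\tau < 20$ everywhere, and $S^\tau < -20$ if $z = -20$ or $x \in \partial B$. So this chain lies in the interior of $J \times B$.

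No small variation of the chain makes all of the inequalities strict, since $\tau$ could then be decreased. By Gordan's alternative, there are numbers $r_i \ge 0$ for $i \in \Z/k$, not all zero, such that $r_{i+1} = 0$ when the $i$th inequality is strict and such that the chain is a critical point of
\[
\sum_i r_{i+1}\big(S^\tau(z_i,x_i,x_{i+1}) - z_{i+1}\big)
\]
The $z_i$-derivative gives $r_i = r_{i+1}S^\tau_z$. Hence all $r_i$ are positive, all of the inequalities are equalities, and the product of the factors $S^\tau_z$ is one. The $x_i$-derivative says that the two values of $y_i$ given by (\ref{eq:generating}) at consecutive steps agree. The chain is therefore a neutral orbit of $H_\tau$. It remains to find the itinerary.

\vspace{3pt}

\noindent {\bf Step 2: The Covering Property.} For a continuous function $U:B \to J$, define the Lax-Oleinik transforms
\[
(\mathcal{L}_jU)(x') = \max_{x \in B_j} \; S^{1/2}(U(x),x,x')
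\]
Call $U$ \emph{flat} if it takes values in $[-\frac{3}{4},\frac{3}{4}]$ and has oscillation at most $1/50$. By (S2), every $\mathcal{L}_jU$ has oscillation at most $1/50$. If $U$ is flat and $h$ is one of its values, then $\mathcal{L}_\pm U$ is within $1/20$ of $(3h \mp 1)/2$. Thus $\mathcal{L}_+U$ is flat if $h \ge 0$ and $\mathcal{L}_-U$ is flat if $h \le 0$. Moreover, by (S2) and (S3), the operator $\mathcal{L}_0$ sends functions with values in $[-2,20]$ to flat functions, and it contracts their uniform distance by a factor of $2$.

Choose $l \ge 1$ with $21 \cdot 2^{-l} \le \epsilon$ and choose $l'$ with $l'\epsilon > 21$. Let $k = l' + l$ and let $U_0$ be the result of applying $\mathcal{L}_0^l$ to the constant $20$. Define $U_{i+1} = \mathcal{L}_{j_i}U_i$ for $0 \le i < k$ as follows. For $i < l'$, choose $j_i = \pm$ so that $U_{i+1}$ is flat. For $i \ge l'$, take $j_i = 0$. Then $|U_k - U_0| \le \epsilon$. Extend $(j_i)$ periodically.

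\vspace{3pt}

\noindent {\bf Step 3: No Chain At $\tau = 0$.} Suppose that $(z_i,x_i)$ is a periodic $0$-chain. Since $z_{-l} \le 20$ and $S^\tau$ is increasing in $z$ and $\tau$, we have $z_0 \le U_0(x_0)$. Let $d_i = U_i(x_i) - z_i$. For $0 \le i < l'$, induction and (S3) give
\[
d_{i+1} \ge S^{1/2}(U_i(x_i),x_i,x_{i+1}) - S^0(z_i,x_i,x_{i+1}) \ge d_i + \epsilon
\]
So $d_{l'} > 21$, which contradicts $z_{l'} \in J$.

\vspace{3pt}

\noindent {\bf Step 4: A Chain At $\tau = 1$.} Given $x_k \in B_{j_0}$, choose $x_{k-1},\dots,x_0$ in turn so that $x_i$ attains the maximum defining $U_{i+1}(x_{i+1})$. Set $z_i = U_i(x_i)$ for $i < k$ and $z_k = U_0(x_k)$. This is a finite $1$-chain, because $U_0 \le U_k + \epsilon$ and $S^{1/2} + \epsilon \le S^1$. Repeating the procedure from $x_0$ produces a $1$-chain that is infinite in the backward direction. By (S1), the chains with a given itinerary form a compact convex set. Any limit of the averages of our chain over shifts by multiples of $k$ is thus a $k$-periodic $1$-chain.
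\end{proof}

\section{Plug Insertion And Reeb Dynamics} \label{sec:insertion}

In this section, we insert the plug into the boundary of a domain and relate its neutral orbits to closed Reeb orbits in the interior. We write $\on{CZ}$ for the Conley-Zehnder index of a non-degenerate closed Reeb orbit and $\on{mi}$ for the mean index of an arbitrary one. The mean index is continuous and $|\on{CZ} - \on{mi}| \le n$ \cite{sz}.

\subsection{The Model Tube} Choose $a > 0$ and a function $\chi:\R \to [0,1]$ supported in $(-a,a)$, with $\chi(u) = 1$ for $|u| \le \max|K| + 1$ and $|\chi'|\max|K| \le 1/2$. On $S^1 \times \R_s \times P$, set
\[
\alpha = \alpha_P + s\,dt \qquad u = s + z + Q \qquad G_* = u + \chi(u)K \qquad T = \{|u| \le a,\; p \in \Pi\}
\]
Then $\partial_sG_* \ge 1/2$ and $\{G_* = 0\} = \{s = -H_*\}$. For a small constant $\kappa > 0$, let
\[
f(w) = e^{-1/(\kappa w)} \text{ for } w > 0 \qquad f(w) = 0 \text{ for } w \le 0 \qquad \eta(w) = \kappa w^2
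\]
Thus $\eta = f/f'$ for $w > 0$. We always assume that $|\eta|$ and $|\eta'|$ are at most $1$ on $[-a-1,a+1]$.

Let $G$ be $C^2$-close to $G_*$ near $T$. We use $w = G$ as a coordinate in place of $s$, and write $s = -H(t,p,w)$. Then $H_w < 0$. Where $w > 0$, put $\rho = -\log f(w)$, so that $\partial_\rho = -\eta\partial_w$ and
\[
\alpha/f(G) = e^\rho\alpha_P - e^\rho H\,dt
\]
The Reeb orbits of this form, parametrized by $t$, are the trajectories of the Hamiltonian $e^\rho H$ on the symplectization of $P$. Writing $X_H$ for the vector field (\ref{eq:characteristics}) at fixed $t$ and $w$, they solve
\begin{equation} \label{eq:reeb}
\dot{p} = X_H - \eta(w)H_w\partial_z \qquad \dot{w} = \eta(w)H_z \qquad \dot{\rho} = -H_z
\end{equation}
The period of a closed orbit is the integral of $-H_w/f'(w)$ with respect to $t$. Its \emph{winding} is its degree over $S^1$. The first two equations extend smoothly across $w = 0$, where they give the characteristics of $\{G = 0\}$.

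We now fix $\Pi$ to be a box containing the support of $K$ in its interior, and large enough for Proposition \ref{prop:plug}. Near $\partial T$ we have $G_* = u$, and in the coordinates of $P$ the system (\ref{eq:reeb}) for $G_*$ becomes
\[
\dot{x}_i = x_ib'(y_i) \qquad \dot{y}_i = y_i - b(y_i) \qquad \dot{z} = z - u + \eta(u) + Q - y \cdot Q_y \qquad \dot{u} = \eta(u)
\]
We take the $x$ and $y$ sides of $\Pi$ large, and then the $z$ side larger still. The vector field then points strictly out of $T$ along every face that meets $\{G_* \ge 0\}$. For fixed $\kappa$ this is an open condition on $G$. Thus, for $G$ near $G_*$,
\begin{equation} \label{eq:repelling}
\text{no Reeb orbit of $\alpha/f(G)$ enters $T$ from the outside}
\end{equation}

Projection along $\partial_z$ to the space of $(t,s,x,y)$ trivializes $\ker\alpha$. We call this the \emph{model framing}.

\begin{lemma}[Index Bound] \label{lem:index_bound} There is a constant $I$, independent of $\kappa$ and of $G$ in a fixed $C^2$-neighborhood of $G_*$, such that every closed Reeb orbit of $\alpha/f(G)$ in $T$ with winding $k$ has $|\on{mi}| \le Ik$ in the model framing.
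\end{lemma}

\begin{proof} On the slices $\{t = \text{const}\}$, the vectors $\partial_\rho$, $\partial_z$, $\partial_{x_i} + y_i\partial_z$ and $\partial_{y_i}$ form a symplectic frame after scaling by $e^{-\rho/2}$. Since $\partial_\rho = -\eta\partial_w$, the system (\ref{eq:reeb}) is uniformly $C^1$-bounded in the variables $(p,\rho)$. The linearized flow in this frame is therefore a path of symplectic matrices of duration $k$ with uniformly bounded generator, and its mean index is at most a constant times $k$. Finally, $T \cap \{G > 0\}$ is homotopy equivalent to $S^1$. The two framings differ over it by a homotopy class of loops, which by continuity does not depend on $G$ or $\kappa$.
\end{proof}

\subsection{Twisted Insertion} Fix an integer $N$ with $2N \ge I + 1$. The next lemma is where the dimension is used a second time.

\begin{lemma}[Twisted Tube] \label{lem:tube} After an arbitrarily $C^0$-small isotopy, any domain $D \subset Y$ has the following structure. There is a collar $\partial D \times [-a-2,a+2]$ with coordinate $u$, in which $D = \{u \ge 0\}$, and a contact form $\alpha$ on $Y$ that is invariant under $V = \partial_u$ on the collar. There is a ball $W \subset \partial D$ and an embedding of a neighborhood of $T$ into $W \times [-a-2,a+2]$ that preserves $\alpha$ and $u$ and has arbitrarily small image. The model framing differs from a framing over $W \times [-a-2,a+2]$ by a loop of degree $N$.
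\end{lemma}

\begin{proof} By Honda-Huang \cite{hh} (see also \cite{ep}), any closed cooriented hypersurface can be made convex by a $C^0$-small isotopy. So we may assume that there is a contact vector field $V$ pointing into $D$ along $\partial D$. Its flow gives a collar with coordinate $u$ and an invariant contact form $\alpha$. There is a point of $\partial D$ where $\alpha(V) > 0$. Otherwise $-V + \epsilon R$ would have positive Hamiltonian near $\partial D$, and it would extend to a Reeb vector field on $Y$ that points out of $D$, although Reeb flows preserve volume. After an invariant rescaling of $\alpha$, we thus have $\alpha = du + \lambda$ over a ball $W$, where $d\lambda$ is symplectic.

Since $n \ge 2$, there is a short embedded circle in a Lagrangian disk in $W$, and $\lambda$ has zero integral over it. Its symplectic normal bundle has rank $2m \ge 2$, so it has a framing of any degree. The isotropic neighborhood theorem gives coordinates $(t,s,x,y)$ near the circle, whose framing has degree $N$, in which
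\[
\lambda = s\,dt - y \cdot dx + d\phi
\]
The function $\phi$ can be taken small near the circle, because the circle is short. With $z = u + \phi$ we get $\alpha = \alpha_P + s\,dt$. For small $\epsilon$, this chart contains a neighborhood of the image of $T$ under the scaling $(s,z,x,y) \mapsto (\epsilon^2s,\epsilon^2z,\epsilon x,\epsilon y)$. Choose a $C^0$-small function $q$ on $\partial D$ that equals $\phi - s - \epsilon^2Q(x/\epsilon,y/\epsilon)$ on the projection of that neighborhood. Now replace $\partial D$ by the graph $\{u = q\}$, the coordinate $u$ by $(u-q)/\epsilon^2$ and the form $\alpha$ by $\alpha/\epsilon^2$.
\end{proof}

Extend $G_*$ from $T$ to the collar by $u$, and then to $Y$ without further zeros. The plugged domain $D_* = \{G_* \ge 0\}$ is isotopic to $D$ inside of the small set $T$, through the domains $\{u + \sigma\chi(u)K \ge 0\}$.

Fix a tubular neighborhood of $\partial D_*$ in $\{|u| < a\}$, with a projection $\pi$ such that $(\pi,G_*)$ are coordinates. Let $\chi_1 \ge 0$ be a cutoff function supported there and equal to $1$ near $\partial D_*$. The domains that are $C^2$-close to $D_*$ are exactly the domains
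\[
D_v = \{G_v \ge 0\} \qquad\text{where}\qquad G_v = G_* + \chi_1 \cdot (v \circ \pi)
\]
and $v$ is a $C^2$-small function on $\partial D_*$. Moreover, $D_v \prec D_{v'}$ if and only if $v < v'$. Let $M$ be an upper bound for $|\alpha(V)|$ and $|du(R)| + 1$ on the collar. We fix $\kappa$ so small that
\begin{equation} \label{eq:kappa}
f(a+2) > (1 + 4M^2)f(a+1)
\end{equation}

\begin{definition}[The Open Set] Let $\mathcal{U}$ be an open $C^2$-ball of functions $v$ centered at $0$, identified with the corresponding set of domains. We take it so small that $G_v$ satisfies (\ref{eq:repelling}) and Lemma \ref{lem:index_bound}, that $H(\cdot,\cdot,0)$ lies in $\mathcal{H}$, that $|G_v - G_*| < \min\{1,a\}$, and that $dG_v(V) \ge 1/2$ and $|dG_v(R)| \le M$ on the collar outside of $T$. The \emph{neutral orbits of $v$} are those of $H(\cdot,\cdot,0)$, and $v$ is \emph{regular} if it has none.
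\end{definition}

A loop in $T \cap \on{int}(D_v)$ can be pushed along $\partial_s$ to $W \times \{a\}$ and contracted there. It is thus contractible in $\on{int}(D_v)$. By Lemma \ref{lem:index_bound} and the choice of $N$, a closed Reeb orbit $\gamma \subset T$ of $\alpha/f(G_v)$ satisfies
\begin{equation} \label{eq:proper}
|\on{mi}(\gamma)| \ge \text{winding of } \gamma
\end{equation}
with respect to such a capping disk. From now on, indices of orbits in $T$ are computed with these disks.

\subsection{Test Hamiltonians} Let $\theta$ be a smooth non-decreasing function of $u$ that is $0$ for $u \le a$ and $1$ for $u \ge a+1$, extended to $Y$ by constants. For $0 < c \le C$ and $v \in \mathcal{U}$, define
\[
h_{v,c} = \big(c + (C-c)\theta\big) \cdot f(G_v)
\]
This is a smooth function on $Y$ that is positive exactly on $\on{int}(D_v)$, and it is non-decreasing in $v$ and $c$. We omit $C$ from the notation. The \emph{core} is the part of $D_*$ lying beyond $\{u = a+1\}$. There $h_{v,c} = Cf(G_*)$ does not depend on $v$ or $c$.

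\begin{lemma}[Tube Or Core] \label{lem:tube_or_core} Every non-constant closed orbit of $h = h_{v,c}$ lies in $T$ or in the core.
\end{lemma}

\begin{proof} The orbit lies in $\{h > 0\}$, since $X_h$ vanishes elsewhere. If it is not contained in $T$, then it misses $T$ by (\ref{eq:repelling}). On the collar outside of $T$ we have $dh(V) > 0$ and $|dh(R)| \le 2M\,dh(V)$ wherever $h > 0$. Since $\alpha$ is $V$-invariant, the derivatives along the orbit are
\[
X_h\big(\alpha(V)/h\big) = -dh(V)/h \qquad\text{and}\qquad X_h(1/h) = -dh(R)/h
\]
The first identity shows that the orbit cannot stay in the collar. So if it meets $\{u \le a+1\}$, it does so along a segment in the collar with both ends on $\{u = a+2\}$. Let $h_0 = Cf(a+2)$ be the value of $h$ at the ends. Along the segment, $\alpha(V)/h$ decreases by at most $2M/h_0$, and so $1/h$ varies by at most $4M^2/h_0$. Thus $h \ge h_0/(1+4M^2)$ on the segment. This contradicts (\ref{eq:kappa}), since $h \le Cf(a+1)$ on $\{u \le a+1\}$.
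\end{proof}

\noindent We call $C$ \emph{admissible} if $Cf(G_*)$ has no closed orbit of period one in the core. The periods of a Reeb flow form a set of measure zero, so almost every $C$ is admissible.

\subsection{From Neutral Orbits To Reeb Orbits} Fix $v < v'$ in $\mathcal{U}$ and let $v_\tau = (1-\tau)v + \tau v'$.

\begin{lemma}[Entering Orbits] \label{lem:entering} For each $k_0$, there are finitely many pairs $(\tau,\gamma)$ where $\tau \in [0,1]$ and $\gamma$ is a neutral orbit of $v_\tau$ with winding at most $k_0$. Each pair has an even \emph{degree}, which is unchanged by passing to a sub-segment, such that the following holds.

If $v$ and $v'$ are regular and $c$ is sufficiently large, then these pairs are in bijection with the pairs $(\tau',\gamma')$ where $\gamma' \subset T$ is a closed Reeb orbit of $\alpha/f(G_{v_{\tau'}})$ with period $c$ and winding at most $k_0$. Here $0 < \tau' < 1$ and $\gamma'$ is non-degenerate with $\on{CZ}(\gamma')$ equal to the degree. The simple orbit underlying $\gamma'$ also has even index, and the period of the continuation of $\gamma'$ has negative $\tau$-derivative.
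\end{lemma}

\begin{proof} Fix $k \le k_0$. For the solution of (\ref{eq:reeb}) with initial value $(p,w)$ and parameter $\tau$, set
\[
\Psi(p,w,\tau) = \Big(p(k) - p, \; \int_0^k H_z\,dt\Big) \in \R^{2n}
\]
The zeros of $\Psi$ with $w = 0$ are the neutral orbits with winding $k$. Since $\dot{\rho} = -H_z$, the zeros with $w > 0$ are the closed Reeb orbits with winding $k$.

Consider a zero with $w = 0$. Since $\eta(0) = \eta'(0) = 0$, the variable $w$ acts to first order as a parameter in $H$. We have $\partial_\tau H > 0$ and $H_w < 0$, so (\ref{eq:monotone}) gives
\[
\alpha_P(\partial_\tau p(k)) > 0 > \alpha_P(\partial_wp(k))
\]
Split $T_pP$ as $\ker\alpha_P \oplus \R\zeta$ as in Proposition \ref{prop:plug}(a). Then we compute
\[
\det\frac{\partial\Psi}{\partial(p,w)} = -\det(A|_{\ker\alpha_P} - \on{Id}) \cdot \alpha_P(\partial_wp(k)) \cdot d\ell_k(\zeta)
\]
This is non-zero with sign $(-1)^n$. The same formula with $\tau$ in place of $w$ shows that $\partial\Psi/\partial(p,\tau)$ is invertible. So the neutral orbits are isolated, and they are finite in number by compactness. Near each of them, the zeros of $\Psi$ form an arc $(p(w),w,\tau(w))$. Applying $\alpha_P$ to the derivative of the first equation shows that $d\tau/dw > 0$ at $w = 0$.

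For small $w > 0$, let $\mathcal{P}$ be the linearized return map of the orbit on this arc, in the coordinates $(p,\rho)$. Then
\[
\det(\mathcal{P} - \on{Id}) = \eta(w) \cdot \det\frac{\partial\Psi}{\partial(p,w)}
\]
The orbit is thus non-degenerate, and its index is even because $\det(\mathcal{P} - \on{Id})$ has sign $(-1)^{n-\on{CZ}}$. The index is constant for small $w > 0$, and we define the degree to be this constant. By uniqueness, the arc of a multiply covered neutral orbit consists of the covers of the orbits on the arc of the underlying simple one.

Along the orbit, $f(w(t))/f(w)$ and $w(t)/w$ extend to smooth positive functions at $w = 0$. Since $1/f' = \eta/f$, the period has the form
\[
w^2e^{1/(\kappa w)}\beta(w) \qquad\text{with $\beta$ smooth and positive near $0$}
\]
For small $w > 0$ this has negative derivative, and it tends to infinity as $w \to 0$. Hence each arc contains exactly one orbit of any sufficiently large period $c$.

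Conversely, consider closed orbits in $T$ with winding $k$ and period tending to infinity. Then the minimum of $w$ on them tends to zero. So does the maximum, since $\rho$ varies by a bounded amount. A subsequence thus converges to a neutral orbit and eventually lies on its arc.
\end{proof}

We record three consequences. All but countably many $v_\tau$ are regular. By (\ref{eq:proper}), the number
\[
N_d(v,v') = \#\{\text{pairs $(\tau,\gamma)$ of degree $d$}\}
\]
is finite for each $d$. Finally, by Proposition \ref{prop:plug}(b),
\begin{equation} \label{eq:positive}
N_d(v,v') > 0 \qquad\text{for some even $d$}
\end{equation}

\section{Filtered Symplectic Homology} \label{sec:homology}

In this section, we recall what we need from Floer theory and derive a wall crossing rule. Fix a Liouville filling of $Y$ with $c_1 = 0$ and a trivialization of its canonical bundle. This grades all closed Reeb orbits, and for a contractible orbit the grading is the one given by any capping disk.

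\subsection{The Homology Of A Hamiltonian} A positive function $h$ on $Y$ is \emph{non-degenerate} if all closed Reeb orbits of $\alpha/h$ are. Such functions are $C^\infty$-dense. A closed orbit is \emph{good} if its index has the same parity as that of the underlying simple orbit. The form $\alpha/h$ bounds a Liouville domain in the completion of the filling. We let $CH_j(h)$ be its positive $S^1$-equivariant symplectic homology over $\Q$, in degree $j$ and action at most one.

\begin{theorem}[{\cite[\S 2]{gu} and \cite[\S 4]{gutt}}] \label{thm:floer} For non-degenerate $h < h'$ there are transfer maps $CH_j(h) \to CH_j(h')$, which are compatible with composition. For non-degenerate $h$ there is a chain complex $C_*$ over $\Q$, freely generated by the good closed orbits, graded by $\on{CZ}$ and filtered by period, with the following property. For $0 < \lambda < \lambda'$, the maps
\[
CH_j(\lambda h) \to CH_j(\lambda'h) \qquad\text{and}\qquad H_j(C^{\le\lambda}_*) \to H_j(C^{\le\lambda'}_*)
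\]
have isomorphic sources, isomorphic targets and equal ranks.
\end{theorem}

\noindent The complex is \cite[Lem 2.1]{gu}. The identification of the transfer map of a rescaling with the map that raises the action bound is explained in \cite[\S 2]{gu} for star-shaped domains, by an argument resting on \cite[Lem 4.15 and 4.16]{gutt} that applies to any Liouville domain.

For an arbitrary smooth $h \ge 0$, we take the inverse limit over non-degenerate functions
\[
E_j(h) = \varprojlim_{h' > h} CH_j(h')
\]
There are induced maps $E_j(h) \to E_j(h')$ for $h \le h'$, compatible with composition.

\subsection{Wall Crossing} Fix an even integer $d$. A \emph{crossing} of a path $h_\sigma$ is a pair $(\sigma,\gamma)$, where $\gamma$ is a non-constant closed orbit of $h_\sigma$ with period one and $|\on{mi}(\gamma) - d| \le n+1$. It is \emph{even} if $0 < \sigma < 1$, the orbit $\gamma$ is non-degenerate, good and of even index, and the period of its continuation has negative $\sigma$-derivative. We write
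\[
\Delta(h) = \dim E_d(h) - \dim E_{d-1}(h)
\]

\begin{lemma}[Wall Crossing] \label{lem:crossing} Let $h_\sigma$ for $\sigma \in [0,1]$ be a smooth path of positive functions.
\begin{itemize}
\item[(a)] Suppose that there are no crossings and $j \in \{d-1,d\}$. Then $\dim E_j(h_\sigma)$ is finite and constant, and so is the rank of $E_j(h_\sigma) \to E_j(h')$ if $h' > h_\sigma$ for all $\sigma$. If the path is non-decreasing, then $E_j(h_0) \to E_j(h_1)$ is an isomorphism.
\item[(b)] Suppose that the path is non-decreasing and that all crossings are even. Then $E_j(h_0) \to E_j(h_1)$ is injective for $j = d$ and surjective for $j = d-1$. Moreover, $\Delta(h_1) - \Delta(h_0)$ is the number of crossings of index $d$.
\end{itemize}
\end{lemma}

\begin{proof} For (a), fix $\sigma$. By compactness there are $\lambda > 1$ and an open $C^\infty$-neighborhood $\mathcal{N}$ of $h_\sigma$ in which no function has a closed orbit with period in $[1,\lambda]$ and $|\on{mi} - d| \le n+1$. For non-degenerate $h \in \mathcal{N}$, there is then no generator of degree $d-1$, $d$ or $d+1$ in this window. So $CH_j(h) \to CH_j(\lambda h)$ is an isomorphism. Shrink $\mathcal{N}$ so that the ratio of any two of its elements is less than $\lambda$. For non-degenerate $h < \tilde{h}$ in $\mathcal{N}$, consider
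\[
CH_j(h) \to CH_j(\tilde{h}) \to CH_j(\lambda h) \to CH_j(\lambda\tilde{h})
\]
Both compositions of two consecutive maps are isomorphisms, so all three maps are. Passing to inverse limits, $E_j(h) \to E_j(\tilde{h})$ is an isomorphism for all $h \le \tilde{h}$ in $\mathcal{N}$, and so is $E_j(h) \to CH_j(\tilde{h})$ when $\tilde{h} > h$ is non-degenerate. All claims follow by comparing the nearby members of the path with $h_\sigma + \epsilon$.

For (b), the crossings are isolated and hence finite in number. By (a), it suffices to treat a short interval $[\sigma_-,\sigma_+]$ around a parameter $\sigma$ with crossing orbits $\gamma_1,\dots,\gamma_r$. Let $h = h_\sigma$. Choose a convex neighborhood $\mathcal{N}$ of $h$ in which every crossing orbit is a continuation of some $\gamma_i$, and choose $\lambda > 1$ with $\lambda^{\pm 1}h \in \mathcal{N}$. For a short enough interval, $h_{\sigma_\pm} \in \mathcal{N}$ and
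\[
\lambda^{-1}h \le h_{\sigma_-} \le h_{\sigma_+} \le \lambda h
\]
The first variation of the period of a continued orbit is $-\int \delta h/h$, so periods do not increase along non-decreasing paths. The continuations have period greater than one at $h_{\sigma_-}$ and less than one at $h_{\sigma_+}$. Hence the straight paths for the two outer inequalities have no crossings.

By (a), our map is thus identified with $CH_j(\lambda^{-1}\tilde{h}) \to CH_j(\lambda\tilde{h})$ for a non-degenerate $\tilde{h}$ slightly above $h$. The quotient $C^{\le\lambda}_*/C^{\le 1/\lambda}_*$ for $\tilde{h}$ vanishes in degrees $d \pm 1$, and in degree $d$ it has one generator for each $\gamma_i$ of index $d$. The long exact sequence of this pair of complexes gives the result.
\end{proof}

\section{Rigidity Of Collars} \label{sec:rigidity}

In this section, we prove Theorem \ref{thm:collar} for the open set $\mathcal{U}$ of Section \ref{sec:insertion}.

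\subsection{Counting Neutral Orbits} The homology of a test Hamiltonian may depend on how its support is embedded in $Y$. The next result shows that the change in $\Delta$ across a collar does not. We set $N_d(v,v) = 0$.

\begin{proposition}[Counting] \label{prop:counting} Let $d$ be even and let $v,v' \in \mathcal{U}$ be regular, with $v < v'$ or $v = v'$. There is a constant $c_0$ with the following property. Let $c_0 \le c \le c' \le C$ with $C$ admissible, and let $\varphi$ be a coorientation preserving contact embedding of a neighborhood of $D_{v'}$ into $Y$. Then
\[
E_j(\varphi_*h_{v,c}) \to E_j(\varphi_*h_{v',c'})
\]
is injective for $j = d$ and surjective for $j = d-1$, these spaces are finite dimensional, and
\[
\Delta(\varphi_*h_{v',c'}) - \Delta(\varphi_*h_{v,c}) = N_d(v,v')
\]
In particular, both maps are isomorphisms if $N_d(v,v') = 0$.
\end{proposition}

\begin{proof} Consider the path that raises $c$ to $c'$ at $v$, and then the path that moves from $v$ to $v'$ at $c'$. Let $h_\sigma$ be the image of either one under $\varphi_*$. By Lemma \ref{lem:tube_or_core} and admissibility, every non-constant orbit of period one comes from $T$. Its index is not changed by $\varphi$, since its capping disk lies in $D_{v'}$. By (\ref{eq:proper}), a crossing has winding at most $k_0 = |d| + n + 1$. Take $c_0$ from Lemma \ref{lem:entering} for this $k_0$, using any segment with regular ends that starts at $v$ in the case $v = v'$. Then the first path has no crossings. The second has only even crossings, and $N_d(v,v')$ of them have index $d$.

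To apply Lemma \ref{lem:crossing}, we must make the Hamiltonians positive. Choose a positive function $h^+$ on $Y$ with $X_{h^+} = \varphi_*R$ near $\varphi(D_{v'})$. We claim that the orbits of period one of $h_\sigma + \epsilon h^+$ cannot accumulate on the zero set of $h_\sigma$ as $\epsilon \to 0$, uniformly in $\sigma$.

Otherwise a sequence of these orbits would converge to an orbit of a limiting $h_\sigma$ that meets the zero set, and thus to a single point $o$. If $o$ is outside of the support of that $h_\sigma$, then the vector fields near $o$ are eventually $\epsilon X_{h^+}$, which has no small closed orbits. If $o$ is on the boundary of the support, then after pulling back by $\varphi$ the vector fields near $o$ have the form
\[
\tilde{c}f'(G)\,Z + \big(\epsilon + \tilde{c}f(G)\big)R \qquad\text{where}\qquad Z = X_G - GR
\]
Here $\tilde{c} > 0$, and $G$ ranges over a convergent sequence of defining functions. Note that $Z \in \xi$ and $dG(Z) = 0$. If the limit has $dG(R) \neq 0$ at $o$, then each $G$ is strictly monotone along the corresponding orbit. If not, then $Z \neq 0$ at $o$ because $dG \neq 0$, and a linear function in a chart increases along both $Z$ and $R$. In either case there is no small closed orbit. This proves the claim.

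The crossings of $h_\sigma + \epsilon h^+$ therefore converge to those of $h_\sigma$. By the implicit function theorem, for small $\epsilon$ they are all even and the same number of them have index $d$. At the ends of the path there is no crossing for any small $\epsilon$, so Lemma \ref{lem:crossing}(a) gives
\begin{equation} \label{eq:regularize}
E_j(h_\sigma) = \varprojlim_{\epsilon \to 0} E_j(h_\sigma + \epsilon h^+) \simeq E_j(h_\sigma + \epsilon h^+) \qquad\text{for $\sigma = 0,1$ and small $\epsilon$}
\end{equation}
The proposition now follows from Lemma \ref{lem:crossing}(b).
\end{proof}

\noindent Taking $\varphi$ to be the inclusion shows that $N_d(v,v'') = N_d(v,v') + N_d(v',v'')$ for regular $v < v' < v''$.

\subsection{Proof Of Theorem \ref{thm:collar}} We will compare test Hamiltonians as follows. Let $\varphi$ and $\varphi'$ be contact embeddings of neighborhoods of $D_v$ and $D_{v'}$ that are the identity on some domain in $\mathcal{U}$, and suppose that $\varphi(D_v)$ lies in the interior of $\varphi'(D_{v'})$. Then for each $c$ and all sufficiently large $c'$,
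\begin{equation} \label{eq:dominate}
\varphi_*h_{v,c} \le \varphi'_*h_{v',c'} \qquad\text{for every } C \ge c'
\end{equation}
Indeed, beyond $\{u = a\}$ both embeddings are the identity and $G_v = G_{v'}$, so $c' \ge c$ suffices there. Elsewhere neither side involves $C$, and the inequality follows from compactness. The same bound holds uniformly for a compact family of maps $\varphi$. We can therefore choose the admissible constant $C$ last.

\begin{proof} (Theorem \ref{thm:collar}(a)) Suppose that $\psi_\sigma$ is such an isotopy, extended to $Y$ by the identity. Write $D_i = D_{v_i}$. After slightly shrinking $D_0$, $D_2$ and $D_3$ and slightly enlarging $D_1$, we may assume that all $v_i$ are regular and that $\psi_1(D_2) \subset \on{int}(D_1)$. By (\ref{eq:positive}), choose an even $d$ with $N_d(v_1,v_2) > 0$.

Fix $c$ above the constants $c_0$ for all pairs $v_i \le v_{i'}$, and let $h = h_{v_2,c}$. By (\ref{eq:dominate}), there are $c \le c' \le c''$ and an admissible $C \ge c''$ such that
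\[
h_{v_0,c} \le (\psi_1)_*h \le h_{v_1,c'} \le h_{v_3,c''} \qquad\text{and}\qquad (\psi_\sigma)_*h \le h_{v_3,c''} \text{ for all } \sigma
\]
The first inequality holds because $\psi_1$ fixes $D_0$. For small $\epsilon$ the path $(\psi_\sigma)_*(h + \epsilon)$ has no crossings, since its members are conjugate to $h + \epsilon$. It lies strictly below $h_{v_3,c''} + \epsilon'$ if $\epsilon \ll \epsilon'$. By Lemma \ref{lem:crossing}(a) and (\ref{eq:regularize}), the spaces $E_j(h)$ and $E_j((\psi_1)_*h)$ thus have the same dimension for $j = d-1$ and $j = d$, and their maps to $E_j(h_{v_3,c''})$ have the same rank.

By Proposition \ref{prop:counting}, the map $E_d((\psi_1)_*h) \to E_d(h_{v_3,c''})$ is therefore injective. It factors through $E_d(h_{v_1,c'})$. Likewise, the surjection $E_{d-1}(h_{v_0,c}) \to E_{d-1}(h_{v_1,c'})$ factors through $E_{d-1}((\psi_1)_*h)$. Hence
\[
\dim E_d(h) \le \dim E_d(h_{v_1,c'}) \qquad\text{and}\qquad \dim E_{d-1}(h) \ge \dim E_{d-1}(h_{v_1,c'})
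\]
This gives $\Delta(h_{v_2,c}) \le \Delta(h_{v_1,c'}) = \Delta(h_{v_1,c})$, which contradicts $N_d(v_1,v_2) > 0$.
\end{proof}

\begin{proof} (Theorem \ref{thm:collar}(b)) Suppose that $\varphi:\on{int}(D_{v_2}) \to \on{int}(D_{v_1})$ is a contactomorphism equal to the identity on $D_{v_0}$. It preserves the coorientation, since $D_{v_0}$ meets every component. After lowering $v_0$, we may assume that it is regular. Choose regular $v$ and $v'$ with $v_1 < v < v' < v_2$, and an even $d$ with $N_d(v,v') > 0$.

For $i = 1,2$, only finitely many neutral orbits of degree $d$ occur among the functions $v_i - \delta$ with $\delta \ge 0$ small. So there is a $\delta_0 > 0$ such that none occur for $0 < \delta \le \delta_0$, and such that $v_0 < v_1 - \delta_0$ and $v' < v_2 - \delta_0$. Since $\varphi$ is a diffeomorphism of the interiors, we can choose $\delta_0 > \delta_1 > \dots > \delta_4 > 0$ such that
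\[
D_{v_1-\delta_1} \prec \varphi(D_{v_2-\delta_2}) \prec D_{v_1-\delta_3} \prec \varphi(D_{v_2-\delta_4})
\]
and such that the four functions appearing here are regular. Fix $c_1$ above the constants $c_0$ for all ordered pairs among the regular functions chosen so far. By (\ref{eq:dominate}), there are $c_1 \le c_2 \le c_3 \le c_4$ and an admissible $C \ge c_4$ for which we have maps
\[
E_j(h_{v_1-\delta_1,c_1}) \to E_j(\varphi_*h_{v_2-\delta_2,c_2}) \to E_j(h_{v_1-\delta_3,c_3}) \to E_j(\varphi_*h_{v_2-\delta_4,c_4})
\]
For $j = d-1$ and $j = d$, both compositions of two consecutive maps are isomorphisms, by Proposition \ref{prop:counting} and the choice of $\delta_0$. So the first map is an isomorphism and
\[
\Delta(h_{v_1-\delta_1,c_1}) = \Delta(\varphi_*h_{v_2-\delta_2,c_2})
\]
Subtract $\Delta(h_{v_0,c_1})$ from both sides, noting that $\varphi_*h_{v_0,c_1} = h_{v_0,c_1}$. Proposition \ref{prop:counting}, applied once to the inclusion and once to $\varphi$, gives
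\[
N_d(v_0,v_1-\delta_1) = N_d(v_0,v_2-\delta_2)
\]
By additivity, the right side exceeds the left by at least $N_d(v,v') > 0$. This is a contradiction.
\end{proof}

\end{document}
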